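\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\begin{document}

\title{A Derived Length Bound for the Minimal Ramification Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We prove that for an odd prime $l$, every finite $l$-group with $d$ generators and derived length $n$ is the Galois group of an extension of $\Q$ in which at most $dn$ primes ramify. A similar bound, with tame ramification, holds over any number field for nilpotent groups whose order is prime to the number of roots of unity in the field.
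\end{abstract}

\section{Introduction}

In 1937, Scholz \cite{Sch} and Reichardt \cite{Re} proved that every finite $l$-group, $l$ an odd prime, is a Galois group over $\Q$. Their construction introduces a new ramified prime at each step of a central series, so a group of order $l^m$ costs up to $m$ primes \cite[Ch.~2]{Se}. Boston and Markin \cite{BM} conjectured that for any nontrivial finite group $G$, the least possible number of ramified places is $\max(1,d(G^{ab}))$, where $d(\cdot)$ is the minimal number of generators. Upper bounds have been given by Geyer and Jarden \cite{GJ}, Plans \cite{Pl}, Kisilevsky and Sonn \cite{KS}, Kisilevsky, Neftin and Sonn \cite{KNS}, Markin and Ullom \cite{MU}, and Rabayev \cite{Ra}.

For a nilpotent group the conjectured number is $d(G)$, however large the group may be. This leads to the following question.

\medskip
\textit{Can nilpotent groups be realized with a number of ramified primes that grows neither with the order nor with the nilpotency class?}
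\medskip

Let $\ram_k(G)$ be the least number of primes that ramify in a $G$-extension of the number field $k$, and let $\ram^t_k(G)$ be the same minimum over tamely ramified extensions. Let $s(k)$ be the rank of $\mO_k^{\times}$ plus the minimal number of generators of the class group of $k$, so that $s(\Q)=0$. We answer the question for groups of odd order and bounded derived length.

\medskip
\noindent\textbf{Theorem \ref{main}}
\textit{Let $G$ be a nontrivial finite nilpotent group of derived length $n$, and let $d=d(G)$.}
\begin{enumerate}
\item[(a)] \textit{If $|G|$ is prime to the number of roots of unity in $k$, then}
$$\ram^t_k(G)\leq d+(n-1)(d+s(k)+1).$$
\item[(b)] \textit{If $G$ is an $l$-group with $l$ odd, then $\ram_{\Q}(G)\leq dn$.}
\end{enumerate}
\textit{If $G$ is not abelian, both bounds may be lowered by $1$.}
\medskip

A group of class $c$ has $n\leq 1+\log_2 c$. Hence $\ram^t_{\Q}(G)=O(d(G)\log\log|G|)$ for all nilpotent groups of odd order, with an absolute constant.

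For an example, let $F$ be free of rank $2$, let $m$ be a power of $3$, and put $R=[F,F]F^m$ and $G=F/[R,R]R^m$. This is a metabelian group of order $m^{m^2+3}$. For $m=27$ the Scholz--Reichardt bound is $2196$ primes, and the conjecture predicts $2$. Theorem \ref{main} shows that $3$ primes suffice for every $m$, and that $4$ suffice if the ramification must be tame.

We do not prove the Boston--Markin conjecture itself for $l$-groups: our bound exceeds the conjectured value by a factor of up to $n$. We do obtain the exact value after multiplying by an abelian group whose rank depends only on $d$ and $n$.

\medskip
\noindent\textbf{Theorem \ref{stable}}
\textit{Let $l$ be odd, let $G$ be a nontrivial finite $l$-group of derived length $n$, and let $A$ be a finite abelian $l$-group with $d(A)\geq(n-1)(d(G)+1)$. Then $\ram^t_{\Q}(G\times A)=d(G\times A)$.}
\medskip

\textbf{Relationship to earlier bounds.} For nilpotent groups of odd order, Plans \cite{Pl} bounds $\ram^t_{\Q}(G)$ by the sum of the ranks of the lower central factors of $G$, the last of which may be omitted when $G$ is not abelian. Markin and Ullom \cite{MU} extend this to the number fields of Theorem \ref{main}(a). These bounds grow at least linearly with the class, already for metabelian groups with two generators. The conjecture is known for semiabelian nilpotent groups \cite{KS}, \cite{KNS}, which are quotients of iterated wreath products of cyclic groups. It was announced for all nilpotent groups of odd order in \cite{CV}, but is treated as open in the later literature; see \cite{KNS}.

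\medskip
\textbf{Method.} We pass through a whole abelian layer of $G$ at once. The Scholz--Reichardt method does this with a single set of $r$ auxiliary primes, where $r$ bounds the rank of a certain group of $S$-units and virtual units. These primes obstruct the next layer, so we exchange them for $r+1$ unobstructed primes, in such a way that the bound $r$ persists. The difficulty is the power residue symbols between a new prime and its own conjugates. These are analogues of the spins of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}, and the Chebotarev density theorem does not control them. We cancel them against symbols between different primes. The density argument that prescribes the latter (Lemma \ref{pairs}) is the one of Khare, Larsen and Ramakrishna \cite[Prop.~10]{KLR}, developed as the doubling method in \cite{FKP}. Here we use $r+1$ primes where doubling would use $r$ pairs.

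\medskip
\textbf{Restriction to odd order.} We use the absence of roots of unity to separate Kummer extensions from nilpotent extensions, in Lemma \ref{kummer}, Proposition \ref{lift} and Lemma \ref{pairs}. This separation fails for quadratic extensions, and our proof does not apply to $2$-groups.

\medskip
\textbf{Organization.} Section \ref{reform} sets up the condition carried through the induction and constructs characters with one new ramified prime. Section \ref{nilp} solves the embedding problems. Section \ref{cheb} exchanges the auxiliary primes and proves Theorem \ref{main}. Sections \ref{products} and \ref{unram} apply the construction to products with abelian groups and to unramified extensions.

\section{Reformulation of the problem}\label{reform}

Fix a number field $k$ and an integer $e>1$ prime to the number of roots of unity in $k$. In particular $e$ is odd. All primes below are finite primes, since an extension of odd degree that is Galois is unramified at infinity. We treat two cases together. In the \textit{tame case} we put $W=\emptyset$. In the \textit{wild case} $k=\Q$, $e$ is a power of a prime $l$, and $W=\{l\}$.

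For a number field $K$, let $\Gamma_K$ be its absolute Galois group. A \textit{character of $K$} is a continuous homomorphism $\chi:\Gamma_K\to\Z/e$. We identify it with a character of the id\`ele class group, sending uniformizers to arithmetic Frobenius elements. Its local components $\chi_{\p}:K_{\p}^{\times}\to\Z/e$ satisfy the reciprocity law
\begin{equation}\label{rec}
\sum_{\p}\chi_{\p}(\alpha)=0\qquad(\alpha\in K^{\times}).
\end{equation}
If $\chi$ is unramified at $\p$, we write $\chi(\p)$ for its value on a uniformizer at $\p$.

\subsection{Restrictions on the ramified primes}

Call a prime $q$ of $k$ \textit{good} if $Nq\equiv1 \bmod e$. Let $q$ be good, and let $\rho:\Gamma_k\to P$ be a homomorphism to a finite group of exponent dividing $e$. Then $\rho$ is tame at $q$. The relation $\sigma\tau\sigma^{-1}=\tau^{Nq}$ shows that the image of a decomposition group at $q$ is abelian. Local class field theory therefore gives a homomorphism $\rho_q:k_q^{\times}\to P$, well defined up to conjugation. The group $k_q^{\times}/k_q^{\times e}$ is free of rank $2$ over $\Z/e$, with a basis consisting of any uniformizer and a unit.

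A \textit{marked set} is a finite set $S$ of good primes with a chosen uniformizer $\varpi_q\in k_q$ for each $q\in S$. We say that $\rho$ is \textit{$S$-Scholz} if it is unramified outside $S\cup W$ and $\rho_q(\varpi_q)=1$ for all $q\in S$. For a prime $l\mid e$, put
$$V_l(S)=\left\{\alpha\in k^{\times}/k^{\times l}:\ l\mid\ord_v\alpha\text{ for }v\notin S,\ \ \alpha\in\varpi_q^{\Z}k_q^{\times l}\text{ for }q\in S\right\},$$
and define the \textit{defect} of $S$ to be $\delta(S)=\max_{l\mid e}\dim_{\mathbb{F}_l}V_l(S)$.

\begin{lem}\label{defect}
$\delta(S)\leq|S|+s(k)$.
\end{lem}

\begin{proof}
The valuations at $S$ map $V_l(S)$ to $\mathbb{F}_l^{S}$, with kernel contained in $V_l(\emptyset)$. The latter is an extension of the $l$-torsion of the class group by $\mO_k^{\times}/\mO_k^{\times l}$. Since $\mu_l\not\subseteq k$, its dimension is at most $s(k)$.
\end{proof}

We will lift a Scholz homomorphism along the derived series of $G$, enlarging $S$ at each step while keeping the same bound on $\delta(S)$.

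\subsection{Transition from characters to Frobenius elements}

In this subsection $K$ is a finite extension of $k$ containing no $e^{th}$ root of unity other than $1$. Fix a primitive $e^{th}$ root of unity $\zeta$, let $N=K(\zeta)$, and let $\omega:\Gamma_K\to(\Z/e)^{\times}$ be the cyclotomic character. The assumption on $K$ says that
\begin{equation}\label{unit}
\text{the elements }\omega(c)-1,\ c\in\Gamma_K,\text{ generate the unit ideal of }\Z/e.
\end{equation}
For $\alpha\in K^{\times}$, define $\kappa_{\alpha}:\Gamma_N\to\Z/e$ by $\gamma(\sqrt[e]{\alpha})=\zeta^{\kappa_{\alpha}(\gamma)}\sqrt[e]{\alpha}$.

Let $\Sigma$ be a finite set of primes of $k$ that contains the divisors of $e$ and is large enough that the ring $\mO_{K,\Sigma}$ of $\Sigma$-integers of $K$ is principal. Let $U=\mO_{K,\Sigma}^{\times}$.

\begin{lem}\label{kummer}
Let $E$ be a finite abelian extension of $K$ containing $\zeta$. Every homomorphism $U\to\Z/e$ has the form $u\mapsto\kappa_u(\gamma)$ for some $\gamma\in\Gamma_E$.
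\end{lem}

\begin{proof}
The kernel of $K^{\times}/K^{\times e}\to E^{\times}/E^{\times e}$ is $H^1(\Gal(E/K),\mu_e)$. Every $c\in\Gal(E/K)$ is central, so $\omega(c)-1$ kills this group, and it vanishes by \eqref{unit}. Since $U\cap K^{\times e}=U^e$, the group $U/U^e$ embeds in $E^{\times}/E^{\times e}$. The lemma now follows from Kummer theory.
\end{proof}

Let $\fV$ be a prime of $N$ that does not lie above $\Sigma$ and has degree one over $K$, and let $\fv$ be the prime of $K$ below it. Define a surjection $\ind_{\fV}:\mO_{\fv}^{\times}\to\Z/e$ by
$$x^{(N\fv-1)/e}\equiv\zeta^{\ind_{\fV}(x)} \bmod \fV.$$
For $\alpha\in K^{\times}$ a unit at $\fv$, we have $\ind_{\fV}(\alpha)=\kappa_{\alpha}(\Frob_{\fV})$. The next lemma is standard; compare \cite{KS}.

\begin{lem}\label{char}
For each prime $\p$ of $K$ above $\Sigma$, let $\lambda_{\p}:K_{\p}^{\times}\to\Z/e$ be a homomorphism, and put $\lambda(\alpha)=\sum_{\p}\lambda_{\p}(\alpha)$. Suppose that $\ind_{\fV}=-\lambda$ on $U$. Then there is a unique character of $K$ that has the components $\lambda_{\p}$ above $\Sigma$, equals $\ind_{\fV}$ on $\mO_{\fv}^{\times}$, and is unramified at all other primes.
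\end{lem}

\begin{proof}
Let $J_{\Sigma}$ be the group of id\`eles that are units at all primes not above $\Sigma$. Since $\mO_{K,\Sigma}$ is principal, the id\`ele class group is $J_{\Sigma}/U$. The continuous homomorphism $x\mapsto\ind_{\fV}(x_{\fv})+\sum_{\p}\lambda_{\p}(x_{\p})$ on $J_{\Sigma}$ vanishes on $U$ by hypothesis.
\end{proof}

\section{Nilpotent groups}\label{nilp}

\subsection{The abelian quotient}

\begin{lem}\label{base}
For $d\geq1$ there are a marked set $S$ and a surjective $S$-Scholz homomorphism $\theta:\Gamma_k\to(\Z/e)^d$ with $|S\cup W|=d$, such that the field cut out by $\theta$ contains no $e^{th}$ root of unity other than $1$.
\end{lem}

\begin{proof}
We construct the coordinates $\theta_i$ in turn. In the wild case, let $\theta_1$ cut out the subfield of degree $e$ of $\Q(\mu_{le})$, and apply the following step for $i\geq2$ only.

Use the preceding subsection with $K=k$ and with $\Sigma$ containing the primes already chosen. Choose $q_i\notin\Sigma$ that splits completely in $k(\zeta,\sqrt[e]{U})$ and in the fields cut out by the earlier $\theta_j$. Lemma \ref{char}, with all $\lambda_{\p}=0$, gives a character $\theta_i$ that is locally trivial at $\Sigma$, is ramified only at $q_i$, and maps $\mO_{q_i}^{\times}$ onto $\Z/e$. By the last property we can choose a uniformizer $\varpi_{q_i}$ on which $\theta_i$ vanishes. Let $S$ be the set of the $q_i$. Each $\theta_j$ with $j\neq i$ is locally trivial at $q_i$, so $\theta$ is $S$-Scholz.

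The inertia groups at $S\cup W$ generate $(\Z/e)^d$, so $\theta$ is surjective. In the tame case the field cut out by $\theta$ meets $k(\zeta)$ in $k$, since $k(\zeta)$ is unramified at $S$. In the wild case it is real.
\end{proof}

\subsection{Lifting through an abelian layer}

\begin{pro}\label{lift}
Let $P$ be a finite nilpotent group of exponent dividing $e$, and let $M$ be an abelian normal subgroup. Let $\rho:\Gamma_k\to P/M$ be surjective and $S$-Scholz, with $\delta(S)\leq r$, and let $K$ be the field it cuts out. There is a set $T=\{t_1,\ldots,t_r\}$ of $r$ good primes outside $S$, split completely in $K$, with the following properties.
\begin{enumerate}
\item[(a)] For each prime $l\mid e$, an element of $V_l(S)$ that is an $l^{th}$ power at every $t_j$ is trivial.
\item[(b)] $\rho$ lifts to a homomorphism $\rho':\Gamma_k\to P$ that is unramified outside $S\cup W\cup T$ and satisfies $\rho'_q(\varpi_q)=1$ for all $q\in S$.
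\end{enumerate}
\end{pro}

\begin{proof}
$(a)$: The field $N=K(\zeta)$ is a nilpotent Galois extension of $k$. If $\alpha\in k^{\times}$ is not an $l^{th}$ power, the Galois group of $x^l-\alpha$ is $\Z/l\rtimes\Gal(k(\mu_l)/k)$, which is not nilpotent because $\mu_l\not\subseteq k$. Hence $V_l(S)$ embeds in $N^{\times}/N^{\times l}$. The compositum of the fields $N(\sqrt[l]{V_l(S)})$ therefore has Galois group $\prod_{l\mid e}\Hom(V_l(S),\mu_l)$ over $N$, and this group has $r$ generators. By the Chebotarev density theorem, these generators are the Frobenius elements of primes of $N$ lying above distinct primes $t_1,\ldots,t_r$ of $k$ that split completely in $N$, are not in $S$, and do not divide $e$. These primes satisfy $(a)$.

$(b)$: Choose normal subgroups $M=M_0\supset M_1\supset\cdots\supset M_b=1$ of $P$ with $M_i/M_{i+1}$ central of prime order in $P/M_{i+1}$. Suppose we have a lift $\rho_i:\Gamma_k\to P/M_i$ with the properties in $(b)$, and identify $M_i/M_{i+1}$ with $\Z/l$.

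We first check that $\rho_i$ lifts to $P/M_{i+1}$ locally. This is clear at the unramified and the infinite places. At $q\in S$, send $\varpi_q$ to $1$ and a generator of $\mO_q^{\times}/\mO_q^{\times e}$ to any lift of its image. At $t\in T$, the local image lies in $M/M_i$, because $t$ splits in $K$. A homomorphism from the free $\Z/e$-module $k_t^{\times}/k_t^{\times e}$ to $M/M_i$ lifts to the abelian group $M/M_{i+1}$. In the wild case $H^2(\Q_l,\Z/l)=0$ by local duality, since $\mu_l\not\subseteq\Q_l$.

The map $H^2(k,\Z/l)\to\prod_vH^2(k_v,\Z/l)$ is injective. Indeed, restriction to $k(\mu_l)$ is injective, and over that field the assertion is the Hasse principle for the Brauer group. So there is a global lift $\phi:\Gamma_k\to P/M_{i+1}$.

It remains to adjust $\phi$. For $v\notin S\cup W\cup T$, the image of inertia at $v$ lies in the central subgroup $\Z/l$. The image of the decomposition group is then abelian, and we get a homomorphism $\phi_v:\mO_v^{\times}\to\Z/l$, trivial for almost all $v$. For $q\in S$ we have $\phi_q(\varpi_q)\in\Z/l$. Together these define a continuous homomorphism to $\Z/l$ from the compact group
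$$B=\prod_{v\notin S\cup W\cup T}\mO_v^{\times}/\mO_v^{\times l}\ \times\ \prod_{q\in S}\varpi_q^{\Z}/\varpi_q^{l\Z}.$$
Let $J$ be the id\`ele group of $k$. We claim that $B\to J/k^{\times}J^l\cong\Gamma_k^{ab}/l$ is injective. If an element of $B$ is congruent modulo $J^l$ to $\alpha\in k^{\times}$, then $\alpha\in V_l(S)$ and $\alpha$ is an $l^{th}$ power at $T$. By $(a)$, $\alpha\in k^{\times l}$, which proves the claim.

By Pontryagin duality, our homomorphism on $B$ extends to a continuous homomorphism $\psi:\Gamma_k\to\Z/l$. Then $\rho_{i+1}=\phi\psi^{-1}$ has the required properties.
\end{proof}

The lift $\rho'$ need not satisfy the Scholz condition at $T$, so Proposition \ref{lift} cannot be iterated as it stands.

\section{Application of the Chebotarev density theorem}\label{cheb}

Keep the notation of Proposition \ref{lift}, and assume that $K$ contains no $e^{th}$ root of unity other than $1$. Let $H=\Gal(K/k)$ and $N=K(\zeta)$. Let $L$ be the field cut out by $\rho'$; it is abelian over $K$. Choose $\Sigma$ and $U$ as in Section \ref{reform}, with $\Sigma\supseteq S\cup W\cup T$. The field
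$$\Omega=L(\zeta,\sqrt[e]{U})$$
is Galois over $K$, abelian over $N$, and unramified outside $\Sigma$.

For $1\leq j\leq r$, fix a prime $\ft_j$ of $K$ above $t_j$ and a homomorphism $\lambda_j:K_{\ft_j}^{\times}\to\Z/e$ that is surjective on the units. We regard $\lambda_j$ as a family of local characters above $\Sigma$ whose other members vanish. Let $\lambda_0$ be the zero family. By Lemma \ref{kummer} with $E=L(\zeta)$, for $0\leq j\leq r$ there is $\gamma_j\in\Gal(\Omega/L(\zeta))$ with $\kappa_u(\gamma_j)=-\lambda_j(u)$ for all $u\in U$.

Let $\cC_j$ be the set of primes of $N$ that do not lie above $\Sigma$, have degree one over $k$, and have Frobenius element $\gamma_j$ in $\Gal(\Omega/N)$. It has positive density, where density always means Dirichlet density among the primes of $N$. If $\fV\in\cC_j$, the prime of $k$ below $\fV$ splits completely in $L(\zeta)$. Lemma \ref{char} attaches to $\fV$ and $\lambda_j$ a character $\eta_{j,\fV}$ of $K$. We write $\fv,\fw$ for the primes of $K$ below $\fV,\fW$.

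\subsection{Pairs of primes}

\begin{lem}\label{pairs}
Let $0\leq i,j\leq r$, let $\cA\subseteq\cC_j$ have positive upper density, and let $x,y:H\to\Z/e$ be functions. For $\fV\in\cC_i$, let $\cA(\fV)$ be the set of $\fW\in\cA$, not above the same prime of $k$ as $\fV$, such that
$$\eta_{i,\fV}(g\fw)=x(g)\quad\text{and}\quad\eta_{j,\fW}(g\fv)=y(g)\qquad\text{for all }g\in H.$$
Then $\cA(\fV)$ has positive upper density for all but finitely many $\fV\in\cC_i$.
\end{lem}

\begin{proof}
We first express both conditions in terms of $\Frob_{\fW}$. Let $\eta^g$ be the character $z\mapsto\eta_{i,\fV}(gz)$ of the id\`eles of $K$, so that $\eta_{i,\fV}(g\fw)=\eta^g(\Frob_{\fW})$. Let $\pi$ generate $\fv\mO_{K,\Sigma}$. Applying \eqref{rec} to $\eta_{j,\fW}$ and $g\pi$ gives
$$\eta_{j,\fW}(g\fv)=-\lambda_j(g\pi)-\kappa_{g\pi}(\Frob_{\fW}).$$
So the conditions say that $\Phi_{\fV}(\Frob_{\fW})=z_{\fV}$, where
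$$\Phi_{\fV}=\left((\eta^g)_{g\in H},(\kappa_{g\pi})_{g\in H}\right):\Gamma_N\longrightarrow(\Z/e)^H\times(\Z/e)^H$$
and $z_{\fV}$ does not depend on $\fW$.

Let $\fV_1,\ldots,\fV_m\in\cC_i$ lie above distinct primes of $k$. Collect the maps $\Phi_{\fV_a}$ into a map $\Phi:\Gamma_N\to X\times Y$, where $X=(\Z/e)^{m|H|}$ records the characters $\eta^g$ and $Y=(\Z/e)^{m|H|}$ records the Kummer characters. We claim that $I=\Phi(\Gamma_{\Omega})$ is all of $X\times Y$.

The $m|H|$ primes $g\fv_a$ of $K$ are distinct, and an inertia group above any one of them lies in $\Gamma_{\Omega}$. Exactly one coordinate of $X$ is nonzero on this inertia group, and it maps the group onto $\Z/e$. The same is true of $Y$. Thus $I$ projects onto $X$ and onto $Y$. Next, $\Gamma_{\Omega}$ is normal in $\Gamma_K$, and if $\Phi(\gamma)=(\xi,\upsilon)$ and $c\in\Gamma_K$, then $\Phi(c\gamma c^{-1})=(\xi,\omega(c)\upsilon)$. Hence $I$ contains $0\times(\omega(c)-1)Y$ for every $c$. By \eqref{unit} it contains $0\times Y$, and the claim follows.

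By the claim and the Chebotarev density theorem, the set of $\fW\in\cC_j$ with $\Phi_{\fV_a}(\Frob_{\fW})\neq z_{\fV_a}$ for every $a$ has density at most $(1-e^{-2|H|})^m$. Up to finitely many primes, $\cA$ is contained in the union of this set and the sets $\cA(\fV_a)$. If $\cA(\fV)$ had density zero for infinitely many $\fV$, we could take all the $\fV_a$ among these and let $m\to\infty$. Then $\cA$ would have density zero, a contradiction.
\end{proof}

\subsection{Cancellation of spins}

If $v$ splits completely in $K$ and $\p\mid v$, we identify $K_{\p}$ with $k_v$.

\begin{pro}\label{cancel}
There are distinct primes $v_0,\ldots,v_r\notin\Sigma$ of $k$ that split completely in $L(\zeta)$, uniformizers $\varpi_m\in k_{v_m}$, and characters $\eta_0,\ldots,\eta_r$ of $K$ with the following properties.
\begin{enumerate}
\item[(a)] The components of $\eta_j$ above $\Sigma$ are given by $\lambda_j$, and $\eta_j$ is unramified outside $\Sigma\cup\{v_j\}$.
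\item[(b)] For each $m$ and each prime $\p\mid v_m$ of $K$, the value $(\eta_j)_{\p}(\varpi_m)$ is independent of $j$.
\item[(c)] $\sum_{\p\mid v_m}(\eta_j)_{\p}(\varpi_m)=1$ for all $j$ and $m$.
\end{enumerate}
\end{pro}

\begin{proof}
For $\fV\in\cC_j$, the tuple $(\eta_{j,\fV}(g\fv))_{g\neq1}$ takes finitely many values. It therefore has a constant value $(s_j(g))_{g\neq1}$ on some subset $\cA_j\subseteq\cC_j$ of positive upper density. Define $s_j(1)$ by requiring $\sum_{g\in H}s_j(g)=1$.

For $i=0,1,\ldots,r$ in turn, choose $\fV_i$ in the infinite set $\cA_i$ as follows. For each $j>i$, apply Lemma \ref{pairs} to $\cA_j$ with $x=s_j$ and $y=s_i$. Take $\fV_i$ outside the finitely many exceptions, and replace each $\cA_j$ with $j>i$ by $\cA_j(\fV_i)$, which still has positive upper density. Let $v_j$ be the prime of $k$ below $\fV_j$, and put $\eta_j=\eta_{j,\fV_j}$. The $v_j$ are distinct, $(a)$ holds, and
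$$\eta_j(g\fv_m)=s_m(g)\qquad\text{unless }j=m\text{ and }g=1.$$
Since $\eta_m$ maps $\mO_{\fv_m}^{\times}$ onto $\Z/e$, there is a uniformizer $\varpi_m$ with $(\eta_m)_{\fv_m}(\varpi_m)=s_m(1)$. Then $(\eta_j)_{g\fv_m}(\varpi_m)=s_m(g)$ for all $j$, $m$ and $g$, which gives $(b)$ and $(c)$.
\end{proof}

Let $S'=S\cup\{v_0,\ldots,v_r\}$, marked by the $\varpi_q$ and the $\varpi_m$.

\begin{lem}\label{twist}
$\rho$ has an $S'$-Scholz lift $\rho'':\Gamma_k\to P$.
\end{lem}

\begin{proof}
We write $M$ additively. It is a $(\Z/e)[H]$-module under conjugation. Use a decomposition group above $\ft_j$ to define $\rho'_{t_j}$, which takes values in $M$. Since $\lambda_j$ identifies $\mO_{t_j}^{\times}/\mO_{t_j}^{\times e}$ with $\Z/e$, there is $a_j\in M$ with $\rho'_{t_j}(u)=\lambda_j(u)a_j$ for all units $u$.

Put $\chi_j=\eta_0-\eta_j$ for $1\leq j\leq r$. Let $f$ be a cocycle on $\Gamma_k$ representing the corestriction of
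$$\sum_{j=1}^r\chi_ja_j\in\Hom(\Gamma_K,M)=H^1(K,M).$$
Then $\rho''(\gamma)=f(\gamma)\rho'(\gamma)$ is a homomorphism lifting $\rho$. If $\tilde g\in\Gamma_k$ lifts $g\in H$, then
\begin{equation}\label{cor}
f(\gamma)=\sum_{j=1}^r\sum_{g\in H}\chi_j(\tilde g^{-1}\gamma\tilde g)\,ga_j\qquad(\gamma\in\Gamma_K).
\end{equation}
In particular, if $v$ splits completely in $K$ and we use a decomposition group above $\p\mid v$, then $f$ corresponds to the homomorphism
$$f_v=\sum_{j=1}^r\sum_{g\in H}(\chi_j)_{g^{-1}\p}\,ga_j:k_v^{\times}\longrightarrow M.$$
There are four kinds of primes outside $W$ to examine.

\textbf{Case 1}: $q\in S$. Each $\chi_j$ is locally trivial at every prime above $q$. By the double coset formula, $f$ is a coboundary on a decomposition group at $q$. There $\rho''$ is conjugate to $\rho'$, so $\rho''_q(\varpi_q)=1$.

\textbf{Case 2}: $t_j\in T$. Proposition \ref{cancel}$(a)$ gives $f_{t_j}=-\lambda_ja_j$. Thus $\rho''_{t_j}$ is trivial on the units, and $\rho''$ is unramified at $t_j$.

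\textbf{Case 3}: $v_m$. The homomorphism $\rho'$ is locally trivial, since $v_m$ splits in $L$. Proposition \ref{cancel}$(b)$ gives $f_{v_m}(\varpi_m)=0$. Hence $\rho''_{v_m}(\varpi_m)=1$.

\textbf{Case 4}: $v\notin S'\cup W\cup T$. Here $\rho'$ is unramified, and the $\chi_j$ are unramified above $v$. By \eqref{cor}, $f$ vanishes on inertia, so $\rho''$ is unramified.
\end{proof}

\subsection{Preservation of the defect and completion of proof}

\begin{lem}\label{keep}
$\delta(S')\leq r$.
\end{lem}

\begin{proof}
Let $l\mid e$ be prime. For $\alpha\in V_l(S')$, let $b_m\in\mathbb{F}_l$ be the class of $\ord_{v_m}\alpha$. Apply \eqref{rec} to $\eta_j$ and $\alpha$, and reduce modulo $l$. At a prime outside $\Sigma\cup S'$, the character is unramified and the valuation of $\alpha$ is divisible by $l$, so there is no contribution. The primes above $\Sigma$ contribute $\lambda_j(\alpha)$. Since $\alpha\in\varpi_m^{b_m}k_{v_m}^{\times l}$, the primes above $v_m$ contribute $b_m$ by Proposition \ref{cancel}$(c)$. Therefore
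$$\lambda_j(\alpha)+b_0+\cdots+b_r\equiv0 \bmod l\qquad(0\leq j\leq r).$$
The case $j=0$ shows that $\alpha\mapsto(b_0,\ldots,b_r)$ maps $V_l(S')$ into a hyperplane of $\mathbb{F}_l^{r+1}$. The other cases then give $\lambda_j(\alpha)\equiv0 \bmod l$. Now $l\mid\ord_{t_j}\alpha$, and $\lambda_j$ modulo $l$ is injective on $\mO_{t_j}^{\times}/\mO_{t_j}^{\times l}$. So $\alpha$ is an $l^{th}$ power at every $t_j$.

If all $b_m$ vanish, then $\alpha\in V_l(S)$, and $\alpha$ is trivial by Proposition \ref{lift}$(a)$. Thus $V_l(S')$ embeds in a space of dimension $r$.
\end{proof}

We can now climb the derived series.

\begin{thm}\label{main}
Let $G$ be a nontrivial finite nilpotent group of derived length $n$, and let $d=d(G)$.
\begin{enumerate}
\item[(a)] If $|G|$ is prime to the number of roots of unity in $k$, then
$$\ram^t_k(G)\leq d+(n-1)(d+s(k)+1).$$
\item[(b)] If $G$ is an $l$-group with $l$ odd, then $\ram_{\Q}(G)\leq dn$.
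\end{enumerate}
If $G$ is not abelian, both bounds may be lowered by $1$.
\end{thm}

\begin{proof}
Work in the tame case for $(a)$ and in the wild case for $(b)$, with $e$ a multiple of the exponent of $G$. Let $G^{(1)}=[G,G]$ and $G^{(i+1)}=[G^{(i)},G^{(i)}]$. Compose the homomorphism of Lemma \ref{base} with a surjection $(\Z/e)^d\to G/G^{(1)}$. This gives a surjective $S_1$-Scholz homomorphism $\rho_1$ with $|S_1\cup W|=d$. By Lemma \ref{defect}, $\delta(S_1)\leq r$, where $r=d+s(k)$ in the tame case and $r=d-1$ in the wild case.

Suppose that $\rho_i:\Gamma_k\to G/G^{(i)}$ is a surjective $S_i$-Scholz lift of $\rho_1$ with $\delta(S_i)\leq r$, where $1\leq i<n$. Let $K$ be the field it cuts out. The maximal abelian subextension of $K/k$ is cut out by $\rho_1$, so $K$ contains no $e^{th}$ root of unity other than $1$. Apply Proposition \ref{lift} and Lemmas \ref{twist} and \ref{keep} with $P=G/G^{(i+1)}$ and $M=G^{(i)}/G^{(i+1)}$. We obtain an $S_{i+1}$-Scholz lift $\rho_{i+1}:\Gamma_k\to P$ with
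$$|S_{i+1}|=|S_i|+r+1,\qquad\delta(S_{i+1})\leq r.$$
It is surjective, because $M\subseteq[P,P]$ lies in the Frattini subgroup of the nilpotent group $P$.

Finally $\rho_n$ maps onto $G$ and is unramified outside $S_n\cup W$, a set of $d+(n-1)(r+1)$ primes. It is tame at $S_n$. This proves $(a)$ and $(b)$. If $n\geq2$, we may stop the last step after Proposition \ref{lift}. The lift $\rho'$ is surjective for the same reason, is tame at $T$, and uses $r$ new primes instead of $r+1$.
\end{proof}

\section{Products with abelian groups}\label{products}

Take $k=\Q$ in the tame case. For any odd multiple $e$ of the exponent of $G$, the proof of Theorem \ref{main} produces a $G$-extension $L/\Q$ and sets $S_1\subseteq S_n$ of primes congruent to $1$ modulo $e$, with
$$|S_1|=d,\qquad|S_n\setminus S_1|=(n-1)(d+1).$$
The field $L$ is unramified outside $S_n$, and its maximal abelian subfield is unramified outside $S_1$. The primes of $S_n\setminus S_1$ are therefore free to be used a second time.

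\begin{thm}\label{stable}
Let $l$ be odd, let $G$ be a nontrivial finite $l$-group of derived length $n$, and let $A$ be a finite abelian $l$-group with $d(A)\geq(n-1)(d(G)+1)$. Then $\ram^t_{\Q}(G\times A)=d(G\times A)$.
\end{thm}

\begin{proof}
Let $e$ be the exponent of $G\times A$. Choose a set $R$ of $d(A)$ primes congruent to $1$ modulo $e$ that contains $S_n\setminus S_1$ and is disjoint from $S_1$. The compositum of the fields $\Q(\mu_q)$, $q\in R$, has a subfield $E$ with Galois group $A$. The field $L\cap E$ is abelian and everywhere unramified, so it is $\Q$. Hence $LE$ is a tame $(G\times A)$-extension, unramified outside a set of $d(G)+d(A)=d(G\times A)$ primes.

No smaller number is possible. In a tame Galois extension of $\Q$, the inertia groups are cyclic and generate the abelianized Galois group, which here needs $d(G\times A)$ generators.
\end{proof}

\section{Application to unramified extensions}\label{unram}

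Tame ramification can be absorbed by a cyclic base field, by the usual argument with Abhyankar's lemma. Our construction bounds the number of primes in its conductor.

\begin{thm}
Let $G$ be a nonabelian nilpotent group of odd order, with exponent $e$, derived length $n$ and $d=d(G)$. There is a cyclic extension $F/\Q$ of degree $e$, whose conductor is a product of $d+(n-1)(d+1)$ primes, that has an everywhere unramified Galois extension with group $G$.
\end{thm}

\begin{proof}
Let $L$, $S_1$ and $S_n$ be as in Section \ref{products}. For each $q\in S_n$, choose a character of conductor $q$ and order $e$, and let $F$ be cut out by their sum. Then $F$ is totally ramified at every prime of $S_n$. Since $S_n\neq S_1$, no subfield of $F$ other than $\Q$ lies in the maximal abelian subfield of $L$. Thus $L\cap F=\Q$ and $\Gal(LF/F)\cong G$.

The extension $LF/\Q$ is unramified outside $S_n$. An inertia group at $q\in S_n$ in $\Gal(LF/\Q)=G\times\Z/e$ is cyclic of order dividing $e$ and maps onto $\Z/e$. It therefore meets $G$ trivially, and $LF/F$ is unramified.
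\end{proof}

\begin{thebibliography}{99}

\bibitem{BM}
N.~Boston and N.~Markin.
\newblock The fewest primes ramified in a $G$-extension of $\mathbb{Q}$.
\newblock {\em Ann. Sci. Math. Qu\'ebec}, 33(2):145--154, 2009.

\bibitem{CV}
A.~Cueto-Hern\'andez and G.~D. Villa-Salvador.
\newblock Nilpotent extensions of number fields with bounded ramification.
\newblock {\em Pacific J. Math.}, 196(2):297--316, 2000.

\bibitem{FKP}
N.~Fakhruddin, C.~Khare, and S.~Patrikis.
\newblock Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations.
\newblock {\em Duke Math. J.}, 170(16):3505--3599, 2021.

\bibitem{FIMR}
J.~B. Friedlander, H.~Iwaniec, B.~Mazur, and K.~Rubin.
\newblock The spin of prime ideals.
\newblock {\em Invent. Math.}, 193(3):697--749, 2013.

\bibitem{GJ}
W.-D. Geyer and M.~Jarden.
\newblock Bounded realization of $l$-groups over global fields.
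\newblock {\em Nagoya Math. J.}, 150:13--62, 1998.

\bibitem{KLR}
C.~Khare, M.~Larsen, and R.~Ramakrishna.
\newblock Constructing semisimple $p$-adic Galois representations with prescribed properties.
\newblock {\em Amer. J. Math.}, 127(4):709--734, 2005.

\bibitem{KNS}
H.~Kisilevsky, D.~Neftin, and J.~Sonn.
\newblock On the minimal ramification problem for semiabelian groups.
\newblock {\em Algebra Number Theory}, 4(8):1077--1090, 2010.

\bibitem{KS}
H.~Kisilevsky and J.~Sonn.
\newblock On the minimal ramification problem for $\ell$-groups.
\newblock {\em Compos. Math.}, 146(3):599--606, 2010.

\bibitem{MU}
N.~Markin and S.~V. Ullom.
\newblock Minimal ramification in nilpotent extensions.
\newblock {\em Pacific J. Math.}, 253(1):125--143, 2011.

\bibitem{Pl}
B.~Plans.
\newblock On the minimal number of ramified primes in some solvable extensions of $\mathbb{Q}$.
\newblock {\em Pacific J. Math.}, 215(2):381--391, 2004.

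\bibitem{Ra}
D.~Rabayev.
\newblock Upper bound on the number of ramified primes for odd order solvable groups.
\newblock arXiv:1611.04103, 2016.

\bibitem{Re}
H.~Reichardt.
\newblock Konstruktion von Zahlk\"orpern mit gegebener Galoisgruppe von Primzahlpotenzordnung.
\newblock {\em J. Reine Angew. Math.}, 177:1--5, 1937.

\bibitem{Sch}
A.~Scholz.
\newblock Konstruktion algebraischer Zahlk\"orper mit beliebiger Gruppe von Primzahlpotenzordnung I.
\newblock {\em Math. Z.}, 42:161--188, 1937.

\bibitem{Se}
J.-P. Serre.
\newblock {\em Topics in Galois theory}.
\newblock Jones and Bartlett, Boston, 1992.

\end{thebibliography}
\end{document}
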